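\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aut}{\operatorname{Aut}_1}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{Tameness of uniformly discrete sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and let $E\subset\C^n$ be an infinite set with $O(R^{2n})$ points in the ball of radius $R$. We prove that a holomorphic automorphism of $\C^n$ with Jacobian $1$ carries $E$ onto an arithmetic progression. In particular, every infinite set whose points are at mutual distance at least $1$ is tame. This answers a question of Rosay and Rudin from 1988. The exponent $2n$ cannot be raised: there is a set with $R^{2n+o(1)}$ points in the ball of radius $R$ which meets every Fatou--Bieberbach domain, and so is not tame. The method also shows that every infinite discrete subgroup of a connected complex semisimple Lie group is tame.
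\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

We begin with notation. We write $\N=\{1,2,\ldots\}$, and $n\ge2$ is a fixed integer. The Euclidean norm of $\C^n$ is $|\cdot|$, the standard basis is $e_1,\ldots,e_n$, and $B(x,r)$ is the open ball with centre $x$ and radius $r$. The Jacobian determinant of a holomorphic map $F$ is $JF$. A set is \emph{discrete} if it has no accumulation point, and for discrete $E\subset\C^n$ we put
\[
N_E(R):=\#\{p\in E:\ |p|\le R\}.
\]
By a \emph{Fatou--Bieberbach domain} we mean the image of an injective holomorphic map $\C^n\to\C^n$. It is classical that some of these domains differ from $\C^n$.

Any two finite subsets of $\C^n$ of the same size are equivalent under a holomorphic automorphism. Rosay and Rudin \cite{RR} discovered that this fails for infinite discrete sets. They called $E$ \emph{tame} if some automorphism maps it onto $\N e_1$, and \emph{very tame} if this can be done with Jacobian $1$. Tame sets are flexible: every permutation of a tame set extends to an automorphism, and its complement is an Oka manifold; see \cite{RR}, \cite{F}. At the other extreme, Rosay and Rudin built discrete sets which meet the image of every nondegenerate holomorphic map $\C^n\to\C^n$. These sets consist of ever finer nets on a sequence of spheres. Among the problems at the end of their paper is the following.\\

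\noindent{\bf Question} \cite{RR}. Let $E\subset\C^n$ be an infinite set in which distinct points are at distance at least $1$. Is $E$ necessarily tame?\\

Two kinds of partial answer are known to us. Buzzard and Lu \cite{BL} and Buzzard \cite{B} proved that lattices are tame, by finding a linear projection under which the lattice leaves wide gaps. Winkelmann \cite{W1} proved that $E$ is tame whenever
\begin{equation}\label{wink}
\sum_{p\in E\setminus\{0\}}|p|^{-(2n-2)}<\infty ,
\end{equation}
by showing that a generic projection of $E$ is then discrete. Condition \eqref{wink} forces $N_E(R)=o(R^{2n-2})$, whereas a set as in the Question may have $N_E(R)$ of order $R^{2n}$ and no arithmetic structure. To our knowledge the Question has remained open. Our main result answers it.

\begin{thm}\label{thm1}
Every infinite discrete set $E\subset\C^n$ with $N_E(R)=O(R^{2n})$ is very tame. In particular, every infinite set whose points are at mutual distance at least $1$ is very tame.
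\end{thm}

Neither hypothesis can be relaxed by any power of the distance to the origin.

\begin{thm}\label{thm2}
For every $\gamma>2$ there are an infinite discrete set $E\subset\C^n$ and a constant $C$ such that
\begin{equation}\label{sep}
|p-q|\ge\exp\big(-C(\log\log(|p|+16))^{\gamma}\big)\quad\text{for all distinct }p,q\in E,
\end{equation}
and $E$ meets every Fatou--Bieberbach domain. This set is not tame.
\end{thm}

By \eqref{sep}, this set has $N_E(R)\le R^{2n}\exp(C'(\log\log R)^\gamma)$ for large $R$. Hence the growth condition $N_E(R)=O(R^\alpha)$ implies tameness if and only if $\alpha\le2n$. We do not determine the threshold within the remaining factor $R^{o(1)}$.

Winkelmann \cite{W2} extended the notion to other manifolds. An infinite discrete subset $E$ of a Stein manifold $X$ is \emph{tame} if, whenever a compact set $K_p\subset X$ is given for each $p\in E$, some automorphism $\Phi$ of $X$ satisfies $\Phi(p)\notin K_p$ for all $p\in E$. For $X=\C^n$ this agrees with the definition above. He showed that certain arithmetic groups, such as $\SL_2(\mathbb Z[i])\subset\SL_2(\C)$, are tame \cite{W2}, \cite{W3}. As far as we know, the case of a general discrete subgroup was undecided, even for cocompact lattices in $\SL_2(\C)$.

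Call a subset $E$ of a Lie group $G$ \emph{uniformly discrete} if $\sup_{x\in G}\#(E\cap Ux)<\infty$ for some neighbourhood $U$ of the identity. Every discrete subgroup has this property.

\begin{thm}\label{thm3}
Every infinite uniformly discrete subset of a connected complex semisimple Lie group is tame. The automorphisms can be chosen to preserve the invariant holomorphic volume form.
\end{thm}

Let us compare the method with an earlier one. To obtain entire functions which are universal for uncountably many translations, Costakis and Sambarino \cite{CS} cut a circle of parameters into short arcs, attached a translation to each arc, and glued the resulting prescriptions with Runge's theorem. Tsirivas \cite{T} replaced the arcs by a two-dimensional polar partition, in which many cells share one term of the given sequence of translations. Our construction resembles this scheme, and we borrow the polar shape of its cells. We draw a polar partition in the plane of a coordinate function, and translate the part of the space lying over each cell by $0$ or by a single common amount $t$. Since $t$ is shared, we know which points of $E$ matter before the cells are drawn.

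One difficulty has no counterpart in \cite{CS} or \cite{T}. Runge's theorem gives no control near the walls of the partition, and there the approximating automorphism may pull remote points of $E$ into the region which we want to clear. However, our automorphisms preserve volume, so the set where this happens has small volume. A small random motion of $E$ then avoids it altogether. Averaging over the special linear group in this way is familiar from the geometry of numbers \cite{S}.

The remaining tools are standard. Shears combined with approximation in one variable are used in \cite{RR}, \cite{BL} and \cite{B}. The limiting process of Section \ref{sec6} is a version of the push-out method of \cite{DE}; see also \cite{F}. The generic projection in the same section is as in \cite{W1}. The proof of Theorem \ref{thm2} follows the principle of \cite{RR} that a bounded map with Jacobian bounded below must hit a sufficiently fine net. Our gain comes from choosing the net at random, in the spirit of \cite{HW}.

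Sections \ref{sec2}--\ref{sec6} contain the proofs of Theorems \ref{thm1} and \ref{thm3}. Theorem \ref{thm2} is proved in Section \ref{sec7}, and Section \ref{sec8} lists some examples.

\section{A common form of Theorems \ref{thm1} and \ref{thm3}: outline of the proof and notation}\label{sec2}

Until the end of Section \ref{sec6}, $G$ is either the additive group $\C^n$ or a nontrivial connected complex semisimple Lie group. We write the group law multiplicatively in both cases. The group $G$ has a bi-invariant holomorphic volume form. We denote the corresponding Haar measure by $\vol$, and the group of holomorphic automorphisms of the manifold $G$ which preserve the form by $\Aut(G)$.

We also fix a connected complex Lie group $\A$ acting on $G$ by elements of $\Aut(G)$. For $G=\C^n$ it consists of the maps $x\mapsto Ax+b$ with $A\in\SL_n(\C)$ and $b\in\C^n$. For semisimple $G$ it is $G\times G$, acting by $x\mapsto gxh^{-1}$.

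\subsection{Coordinates}

\begin{lem}\label{lem1}
There are holomorphic functions $\la_1,\ldots,\la_d$ on $G$ and holomorphic homomorphisms $u_1,\ldots,u_d:\C\to G$ such that
\begin{enumerate}
\item[(a)] $(\la_1,\ldots,\la_d):G\to\C^d$ is a proper embedding;
\item[(b)] $\la_i(u_i(t)x)=\la_i(x)$ for all $t\in\C$ and $x\in G$;
\item[(c)] $u_i(t)$ leaves every compact subset of $G$ as $t\to\infty$;
\item[(d)] for every $i$ and all distinct $x,x'\in G$, some $a\in\A$ satisfies $\la_i(a(x))\ne\la_i(a(x'))$.
\end{enumerate}
\end{lem}

We measure distances in $G$ by the complete metric $\max_i|\la_i(x)-\la_i(y)|$. For $r\ge0$ we put
\[
P_r:=\{x\in G:\ \max_i|\la_i(x)|\le r\},\qquad P_r^\circ:=\{x\in G:\ \max_i|\la_i(x)|<r\}.
\]
The sets $P_r$ are compact and exhaust $G$. We say that $\Psi\in\Aut(G)$ is \emph{$\e$-small on $P_r$} if both $\Psi$ and $\Psi^{-1}$ move each point of $P_r$ by less than $\e$.

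\subsection{Diffuse sets}
Call a discrete set $E\subset G$ \emph{diffuse} if for every neighbourhood $V$ of the identity in $\A$ there is $\beta>0$ with the following property: for each Borel set $Z\subset G$ with $\vol Z<\beta$, some $a\in V$ satisfies $a(E)\cap Z=\emptyset$. Subsets of a diffuse set are diffuse, and so are its images under elements of $\A$.

\begin{lem}\label{lem2}
Discrete sets $E\subset\C^n$ with $N_E(R)=O(R^{2n})$ are diffuse, and so are uniformly discrete subsets of a semisimple $G$. In particular, finite sets are diffuse.
\end{lem}

Lemmas \ref{lem1} and \ref{lem2} are proved in Section \ref{sec5}. In Section \ref{sec6} we derive Theorems \ref{thm1} and \ref{thm3} from the next statement.

\begin{thm}\label{thm4}
Let $E\subset G$ be diffuse, and let a compact set $K_p\subset G$ be given for each $p\in E$. Then some $\Phi\in\Aut(G)$ satisfies $\Phi(p)\notin K_p$ for all $p\in E$.
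\end{thm}

Theorem \ref{thm4} is obtained by iterating the following proposition.

\begin{prop}\label{prop1}
Let $r\ge0$, let $E\subset G\setminus P_r$ be a diffuse subset of $G$, let $K\subset G$ be compact and let $\e>0$. Then there is $\Psi\in\Aut(G)$ which is $\e$-small on $P_r$ and satisfies $\Psi(E)\cap K=\emptyset$.
\end{prop}

\subsection{Step maps}
A \emph{polar partition with central radius $\rho>0$} is given by radii $\rho=\rho_1<\cdots<\rho_J<\rho_{J+1}=\infty$ and angles $\theta_1<\cdots<\theta_L<\theta_{L+1}=\theta_1+2\pi$, where $L\ge2$. Its \emph{cells} are the central disc $\{|\zeta|<\rho\}$ and the sets
\[
\{se^{i\theta}:\ \rho_j<s<\rho_{j+1},\ \theta_l<\theta<\theta_{l+1}\},\qquad j\le J,\ l\le L.
\]
The complement of the union of the cells is called the \emph{wall}.

Take $d$ polar partitions with the same central radius $\rho$, and with walls $\Gamma_1,\ldots,\Gamma_d$. Let $\varphi_i:\C\to\C$ be constant on each cell of the $i$-th partition, and zero on the central disc and on $\Gamma_i$. Put
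\begin{equation}\label{step}
T_i(x):=u_i\big(\varphi_i(\la_i(x))\big)\,x,\qquad T:=T_d\circ\cdots\circ T_1 .
\end{equation}
We call $T$ a \emph{step map with central radius $\rho$}. By (b), each $T_i$ is a bijection, and its inverse is obtained by changing the sign of $\varphi_i$. The next lemma clears a compact set by a step map, and the one after it replaces the step map by automorphisms.

\begin{lem}\label{lem3}
Let $r\ge0$ and let $K'\subset G$ be compact. Let $E$ be a discrete subset of $G$, disjoint from $P_r$, on which every $\la_i$ is injective. Then there are a step map $T$ with central radius $\rho>r$ and a neighbourhood $V$ of the identity in $\A$ such that $T(a(E))\cap K'=\emptyset$ for all $a\in V$.
\end{lem}

\begin{lem}\label{lem4}
Let $T$ be a step map with central radius $\rho$, let $K\subset G$ be compact, and let $K'$ be a compact neighbourhood of $K$. Then there are $S_\nu\in\Aut(G)$, $\nu\in\N$, such that $S_\nu$ and $S_\nu^{-1}$ tend to the identity locally uniformly on $P_\rho^\circ$, and
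\[
\vol\big(S_\nu^{-1}(K)\setminus T^{-1}(K')\big)\to0\quad\text{as }\nu\to\infty.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop1} from the lemmas]
Choose $r'>r$ with $E\cap P_{r'}=\emptyset$. By (d), for distinct $p,q\in E$ the equation $\la_i(a(p))=\la_i(a(q))$ defines a nowhere dense analytic subset of $\A$. Baire's theorem gives $a_0\in\A$, as close to the identity as we wish, such that every $\la_i$ is injective on $a_0(E)$. We may also require that $a_0(P_r)\subset P_{r'}$, that $a_0(E)\cap P_{r'}=\emptyset$, and that $a_0$ is $\e/2$-small on $P_{r'}$. It suffices to prove the proposition for $a_0(E)$ and $r'$, with a smaller $\e$, and then to compose with $a_0$. So we assume from now on that every $\la_i$ is injective on $E$.

Let $K'$ be a compact neighbourhood of $K$. Take $T,\rho,V$ from Lemma \ref{lem3}, and then $S_\nu$ from Lemma \ref{lem4}. Fix $r''\in(r,\rho)$. Shrink $V$ so that every $a\in V$ is $\e/2$-small on $P_{r''}$ and maps $P_r$ into $P_{r''}$. Then $S_\nu\circ a$ is $\e$-small on $P_r$ for all $a\in V$, once $\nu$ is large.

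Since $E$ is diffuse, for large $\nu$ there is $a\in V$ such that $a(E)$ misses $S_\nu^{-1}(K)\setminus T^{-1}(K')$. By Lemma \ref{lem3}, $a(E)$ also misses $T^{-1}(K')$. Hence it misses $S_\nu^{-1}(K)$, and we take $\Psi:=S_\nu\circ a$.
\end{proof}

\section{Construction of the partitions}\label{sec3}

In this section we prove Lemma \ref{lem3}. The order of the choices matters: first the translation, then the relevant points, and only then the cells.

\subsection{Step 1. The common translation}
The set $E_0:=E\cap K'$ is finite. Since $E\cap P_r=\emptyset$, for each $p\in E_0$ we can choose an index $i(p)$ with $|\la_{i(p)}(p)|>r$. Define the finite sets of \emph{marked values}
\[
M_j:=\{\la_j(p):\ p\in E_0,\ i(p)=j\},\qquad j=1,\ldots,d.
\]
As $\la_j$ is injective on $E$, we have for every $p\in E$
\begin{equation}\label{marked}
\la_j(p)\in M_j\iff p\in E_0\ \text{ and }\ i(p)=j .
\end{equation}
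Let $p\in E_0$ and $j\ne i(p)$. By \eqref{marked}, the value at $0$ of the entire function $t\mapsto\la_j(u_{i(p)}(t)p)$ is not in $M_j$. So this function takes values in $M_j$ for only countably many $t$. In view of (c), we can fix a single $t\in\C$ such that the points $p^*:=u_{i(p)}(t)p$ satisfy
\begin{equation}\label{star}
p^*\notin K',\qquad \la_j(p^*)\notin M_j\qquad(p\in E_0,\ j\ne i(p)).
\end{equation}
For $p\in E\setminus E_0$ put $p^*:=p$. Thus $p^*\notin K'$ for every $p\in E$.

\subsection{Step 2. The relevant points}
Let $H$ be the finite set of products $u_d(t_d)\cdots u_1(t_1)$ with all $t_i\in\{0,t\}$. Fix a compact neighbourhood $V_0$ of the identity in $\A$. The set
\[
E_1:=\{p\in E:\ a(p)\in H^{-1}K'\ \text{for some }a\in V_0\}
\]
is the intersection of $E$ with a compact set, so it is finite. It contains $E_0$.

If $T$ is any step map whose functions $\varphi_i$ take only the values $0$ and $t$, then $T(x)\in Hx$ for all $x$. Consequently
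\begin{equation}\label{far}
T(a(p))\notin K'\qquad(p\in E\setminus E_1,\ a\in V_0),
\end{equation}
whatever the partitions may be.

\subsection{Step 3. The final partitions}
For each $j$ let $Y_j\supset M_j$ be the finite set of all values $\la_j(p)$ and $\la_j(p^*)$ with $p\in E_1$. Choose $\rho>r$ smaller than the modulus of every point of $\bigcup_jY_j$ outside the disc $|\zeta|\le r$.

We draw the $j$-th polar partition with central radius $\rho$. Its circles separate the different moduli, and its rays the different arguments, of the points of $Y_j$ outside the central disc. We take care that the wall contains no point of $Y_j$. Every cell other than the central disc then contains at most one point of $Y_j$.

Put $\varphi_j:=t$ on the cells which contain a point of $M_j$, and $\varphi_j:=0$ elsewhere. The central disc contains no point of $M_j$, so \eqref{step} defines a step map $T$.

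\subsection{Properties of the partitions}
By construction, $\varphi_j=t$ near each point of $M_j$, and $\varphi_j=0$ near each point of $Y_j\setminus M_j$.

If $p\in E_1\setminus E_0$, then by \eqref{marked} every $T_j$ is the identity near $p$. Let $p\in E_0$ and $i=i(p)$. By \eqref{marked}, the maps $T_j$ with $j<i$ are the identity near $p$, while $T_i$ is left translation by $u_i(t)$ near $p$. By \eqref{star}, the maps $T_j$ with $j>i$ are the identity near $p^*$.

In both cases $T$ is continuous at $p$, and $T(p)=p^*$ lies outside the closed set $K'$. Since $E_1$ is finite, there is a neighbourhood $V\subset V_0$ of the identity such that $T(a(p))\notin K'$ for all $p\in E_1$ and $a\in V$. Together with \eqref{far}, this proves Lemma \ref{lem3}. \qed

\section{Construction and properties of the shears}\label{sec4}

We now prove Lemma \ref{lem4}.

\subsection{Construction of the shears}
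The function $\varphi_i$ is holomorphic on the open set $\C\setminus\Gamma_i$, and $\Gamma_i\cup\{\infty\}$ is connected. By Runge's theorem there are polynomials $f_{i,\nu}$ which tend to $\varphi_i$ locally uniformly on $\C\setminus\Gamma_i$. Put
\[
S_{i,\nu}(x):=u_i\big(f_{i,\nu}(\la_i(x))\big)\,x,\qquad S_\nu:=S_{d,\nu}\circ\cdots\circ S_{1,\nu}.
\]
By (b), $S_{i,\nu}$ is an automorphism, and its inverse is obtained by changing the sign of $f_{i,\nu}$.

Let $\xi_i$ be the vector field which generates the flow $x\mapsto u_i(t)x$. It has divergence zero, and $\xi_i\la_i=0$. So $(f_{i,\nu}\circ\la_i)\,\xi_i$ also has divergence zero, and $S_{i,\nu}$ is its time-one map. Thus $S_\nu\in\Aut(G)$.

\subsection{Properties of the shears}
We have $S_{i,\nu}^{\pm1}\to T_i^{\pm1}$ locally uniformly on the open set $G\setminus\la_i^{-1}(\Gamma_i)$, where $T_i^{\pm1}$ is continuous. This open set contains $P_\rho^\circ$, on which $T_i$ is the identity. Hence $S_\nu^{\pm1}$ tends to the identity locally uniformly on $P^\circ_\rho$.

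By (d), $\la_i$ is not constant, so it is a submersion outside a proper analytic subset. Therefore $\la_i^{-1}(\Gamma_i)$ has volume zero. Each $T_j$ is pieced together from finitely many left translations, so it maps null sets to null sets.

For $y\in G$ define $y_d:=y$ and $y_{i-1}:=T_i^{-1}(y_i)$. By the preceding paragraph, for almost every $y$ we have
\[
\la_i(y_{i-1})=\la_i(y_i)\notin\Gamma_i,\qquad i=1,\ldots,d.
\]
For such $y$, applying the convergence above $d$ times gives $S_\nu^{-1}(y)\to y_0=T^{-1}(y)$. Moreover $T$ is continuous at $y_0$. Hence
\[
T(S_\nu^{-1}(y))\to y\quad\text{for almost every }y\in G.
\]
Since $K$ has finite volume and lies in the interior of $K'$, dominated convergence shows that the volume of
\[
W_\nu:=\{y\in K:\ T(S_\nu^{-1}(y))\notin K'\}
\]
tends to $0$. Finally, $S_\nu^{-1}(K)\setminus T^{-1}(K')=S_\nu^{-1}(W_\nu)$ has the same volume as $W_\nu$. \qed

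\section{Proofs of Lemmas \ref{lem1} and \ref{lem2}}\label{sec5}

\begin{proof}[Proof of Lemma \ref{lem1}]
For $G=\C^n$, let $\la_i$ be the $i$-th coordinate and let $u_i(t):=te_{i+1}$, with indices modulo $n$. Property (d) holds because $\SL_n(\C)$ acts transitively on $\C^n\setminus\{0\}$.

Let $G$ be semisimple. We use the following standard facts \cite{OV}. The group $G$ has a faithful holomorphic representation of finite dimension. Every such representation is completely reducible and has closed image in a special linear group, and root vectors act in it nilpotently.

After discarding repeated summands, we may regard $G$ as a closed subgroup of $\SL_m(\C)$ such that $\C^m$ is a sum of pairwise inequivalent irreducible representations. The space of row vectors has the same property. In either space, every invariant subspace is a sum of some of the summands. So a vector with a nonzero component in each summand is \emph{cyclic}, that is, its orbit spans the space.

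Let $X\ne0$ be a root vector and put $u(t):=\exp(tX)$. This is a nonconstant polynomial in $t$. Every irreducible summand of the row space contains a nonzero vector annihilated by $X$. Adding these vectors, we get a cyclic row $\eta$ with $\eta u(t)=\eta$ for all $t$. Let $v$ be a cyclic column. Choose $g_j,h_k\in G$ so that the rows $\eta g_j$ and the columns $h_kv$, $1\le j,k\le m$, form bases. Set
\[
\la_{jk}(x):=\eta g_j\,x\,h_kv,\qquad u_{jk}(t):=g_j^{-1}u(t)g_j .
\]
The $\la_{jk}$ are linear coordinates on the space of matrices, in which $G$ is closed. This gives (a), and (b) and (c) are clear. If (d) failed, we would have $\eta g(x-x')hv=0$ for all $g,h\in G$. Since $\eta$ and $v$ are cyclic, this forces $x=x'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
Given $V$, we find a random element $a$ of $V$ and a constant $C$ such that
\begin{equation}\label{mean}
\mathbb E\,\#(a(E)\cap Z)\le C\vol Z
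\end{equation}
for every Borel set $Z$. Then $\beta=1/C$ has the required property.

Let $G$ be semisimple, and let $U$ be as in the definition of uniform discreteness. Let $a$ be left translation by a uniformly distributed element of a small compact neighbourhood $W$ of the identity, with $W^{-1}\subset U$. By the right invariance of $\vol$, the left side of \eqref{mean} equals
\[
\sum_{p\in E}\frac{\vol(Wp\cap Z)}{\vol W}=\frac1{\vol W}\int_Z\#(E\cap W^{-1}x)\,d\vol(x)\le C\vol Z .
\]

Let $G=\C^n$. Take $a(x)=Ax+b$ with $A$ and $b$ independent. Here $b$ is uniform in a small ball about $0$, of radius at most $1$. The matrix $A$ has a smooth density on $\SL_n(\C)$, supported so close to $I$ that $a\in V$ and $\|A-I\|\le\frac12$. We choose this density invariant under conjugation by $\mathrm{SU}(n)$.

The map $A\mapsto Ae_1$ is a submersion, so $Ae_1$ has a bounded density on $\C^n$. By the invariance, the same bound holds for $A\theta$ whenever $|\theta|=1$. So for $|p|\ge1$ the density of $Ap$, and hence that of $a(p)$, is at most $C_1|p|^{-2n}$. For $|p|<1$ the density of $a(p)$ is bounded because of $b$.

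Thus for every $p$ the density of $a(p)$ is at most $C_2(1+|p|)^{-2n}$. It vanishes at $x$ unless $\frac12|p|-1\le|x|\le\frac32|p|+1$, and in that case $|p|\le2|x|+2$ and $1+|x|\le2(1+|p|)$. The sum of the densities over $p\in E$ is therefore at most
\[
C_2\,2^{2n}(1+|x|)^{-2n}\,N_E(2|x|+2)\le C .
\]
Integration over $Z$ gives \eqref{mean}.
\end{proof}

\section{Final step of the proofs of Theorems \ref{thm1} and \ref{thm3}}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $K_p^+$ be a compact neighbourhood of $K_p$. We construct $\Phi_k\in\Aut(G)$ and numbers $r_k,s_k$ increasing to infinity such that, for all $k\ge0$,
\begin{enumerate}
\item[1)] $\Phi_k(p)\notin K_p^+$ for $p\in E\cap P_{r_k}$;
\item[2)] $\Phi_k(P_{r_k})\subset P_{s_k}^\circ$ and $\Phi_k(E\setminus P_{r_k})\cap P_{s_k}=\emptyset$;
\item[3)] $\Phi_{k+1}$ is within distance $2^{-k}$ of $\Phi_k$ on $P_{r_k}$, and $\Phi_{k+1}^{-1}$ is within distance $2^{-k}$ of $\Phi_k^{-1}$ on $P_{s_k}$.
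\end{enumerate}
The set $P_0$ has at most one point. After moving $E$ by an element of $\A$, we may assume that $E\cap P_0=\emptyset$. We start with $\Phi_0=\mathrm{id}$, $r_0=0$, and $s_0>0$ so small that $E\cap P_{s_0}=\emptyset$.

Suppose that $\Phi_k,r_k,s_k$ satisfy 1) and 2). Choose $r_{k+1}>r_k+1$ with $\Phi_k^{-1}(P_{s_k})\subset P^\circ_{r_{k+1}}$. The set
\[
E':=\Phi_k\big(E\cap(P_{r_{k+1}}\setminus P_{r_k})\big)
\]
is finite, hence diffuse, and by 2) it misses $P_{s_k}$. Proposition \ref{prop1} gives $\Theta\in\Aut(G)$, as small as we wish on $P_{s_k}$, which maps $E'$ outside the union of the sets $K_p^+$ with $p\in E\cap P_{r_{k+1}}$.

Put $\Phi':=\Theta\circ\Phi_k$, and recall that $\Phi_k(P_{r_k})\subset P_{s_k}$. If $\Theta$ is small enough, then:
\begin{itemize}
\item $\Phi'(p)\notin K_p^+$ for all $p\in E\cap P_{r_{k+1}}$;
\item $\Phi'^{-1}(P_{s_k})\subset P^\circ_{r_{k+1}}$;
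\item 3) holds with $\Phi'$ in place of $\Phi_{k+1}$ and $2^{-k-1}$ in place of $2^{-k}$.
\end{itemize}

Next choose $s_{k+1}>s_k+1$ with $\Phi'(P_{r_{k+1}})\subset P^\circ_{s_{k+1}}$. Proposition \ref{prop1} gives $\Psi\in\Aut(G)$, as small as we wish on $P_{r_{k+1}}$, such that
\[
\Psi(E\setminus P_{r_{k+1}})\cap\Phi'^{-1}(P_{s_{k+1}})=\emptyset .
\]
If $\Psi$ is small enough, then $\Phi_{k+1}:=\Phi'\circ\Psi$ satisfies 3), as well as 1) and 2) with $k+1$ in place of $k$. This completes the induction.

By 3), the sequences $(\Phi_k)$ and $(\Phi_k^{-1})$ converge locally uniformly to holomorphic self-maps of $G$. The two limits are mutually inverse and preserve the volume form. Thus $\Phi:=\lim\Phi_k$ belongs to $\Aut(G)$. By 1), $\Phi(p)$ is not an interior point of $K_p^+$, and so $\Phi(p)\notin K_p$.
\end{proof}

Theorem \ref{thm3} follows at once from Theorem \ref{thm4} and Lemma \ref{lem2}.

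\begin{proof}[Proof of Theorem \ref{thm1}]
A set whose points are at mutual distance at least $1$ has $N_E(R)\le(2R+1)^{2n}$. So it is enough to prove the first assertion.

Write $E=\{p_1,p_2,\ldots\}$. By Theorem \ref{thm4} and Lemma \ref{lem2}, there is $\Phi\in\Aut(\C^n)$ such that the points $q_j:=\Phi(p_j)$ satisfy $|q_j|\ge j$. Let $\theta$ be a uniformly distributed unit vector. For every $s>0$,
\[
\mathbb P\big(|\langle q_j,\theta\rangle|\le s\big)\le Cs^2/j^2 .
\]
By the Borel--Cantelli lemma, $\langle q_j,\theta\rangle\to\infty$ almost surely. These numbers are also almost surely distinct. After applying an element of $\mathrm{SU}(n)$, we may therefore assume that $q_j=(q_j',c_j)\in\C^{n-1}\times\C$, where the $c_j$ are distinct and tend to infinity.

By the classical interpolation theorem, there are entire maps $f:\C\to\C^{n-1}$ and $g:\C\to\C$ with
\[
f(c_j)=(j,0,\ldots,0)-q_j',\qquad g(j)=-c_j\qquad(j\in\N).
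\]
The shear $(z',z_n)\mapsto(z'+f(z_n),z_n)$, followed by the shear $(z',z_n)\mapsto(z',z_n+g(z_1))$, maps $q_j$ to $je_1$. Both shears have Jacobian $1$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec7}

Fix $\gamma>2$ and $\tau>0$ with $2+2\tau<\gamma$. In this section $c$ and $C$ denote positive constants which depend only on $n$, $\gamma$ and $\tau$.

\subsection{Construction of the set}
Identify $\C^n$ with $\R^{2n}$ and put
\[
\Sigma_0:=[-1,1)^{2n},\qquad \Sigma_j:=[-2^j,2^j)^{2n}\setminus[-2^{j-1},2^{j-1})^{2n}\quad(j\ge1).
\]
Partition $\Sigma_j$ into half-open dyadic cubes of side $\sigma_j:=2^{-\lceil(\log(j+1))^\gamma\rceil}$. Two distinct cubes are \emph{neighbours} if their closures meet. The ratios $\sigma_j/\sigma_{j+1}$ lie in $[1,C]$. Hence each cube has at most $D\le C$ neighbours, and a cube of $\Sigma_j$ is at distance at least $c\sigma_j$ from every other cube which is not its neighbour.

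For each cube $Q$ choose a uniformly distributed point $x_Q\in Q$ and toss a fair coin, all independently. Let $E$ consist of those $x_Q$ for which $Q$ shows heads and all its neighbours show tails. Then $E$ is discrete. If $p\in E\cap\Sigma_j$, every other point of $E$ is at distance at least $c\sigma_j$ from $p$, and $j\le C\log(|p|+16)$. This gives \eqref{sep}.

For a Borel set $Y$ put
\[
\mu(Y):=\sum_Q\frac{\vol(Y\cap Q)}{\vol Q}\ \ge\ \vol Y .
\]

\begin{lem}\label{lem5}
$\mathbb P(E\cap Y=\emptyset)\le e^{-c\mu(Y)}$. In particular, $E$ is almost surely infinite.
\end{lem}

\begin{proof}
Colour the cubes with $D^2+1$ colours so that two cubes of the same colour are not neighbours and have no common neighbour. For the cubes of one colour, the events $x_Q\in E\cap Y$ are independent. Each has probability at least $2^{-D-1}\vol(Y\cap Q)/\vol Q$. It remains to take a colour which contributes at least $\mu(Y)/(D^2+1)$ to $\mu(Y)$.
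\end{proof}

\subsection{Three lemmas on injective maps}
For $k\in\N$ put
\[
m:=2^k,\qquad \kappa:=k^{1+\tau},\qquad \de:=1/\kappa .
\]
All statements below are made for sufficiently large $k$. Let $\F_k$ be the set of injective holomorphic maps $F:B(0,1+5\de)\to\C^n$ with
\[
|JF(0)|\ge1,\qquad \max_{|x|\le1}|F(x)|\ge e^m,\qquad \sup|F|\le e^{2m}.
\]
For such a map, $JF$ has no zeros and $\vol F(X)=\int_X|JF|^2$ for every Borel set $X$. Define
\[
X_F:=\{x:\ |x|\le1+3\de,\ |JF(x)|\ge e^{-m}\}.
\]

\begin{lem}\label{lem6}
Every $F\in\F_k$ satisfies $\mu(F(X_F))\ge e^{\kappa}$.
\end{lem}

\begin{proof}
{\bf Case 1.} Suppose that $|JF(x_0)|\ge e^\kappa$ for some $x_0\in B(0,1+2\de)$. Since $|JF|^2$ is subharmonic, its integral over $B(x_0,\de)$ is at least $c\de^{2n}e^{2\kappa}$. The part of this ball outside $X_F$ contributes at most $1$. Hence $\vol F(X_F)\ge e^\kappa$.

{\bf Case 2.} Otherwise $h:=\kappa-\log|JF|$ is positive and pluriharmonic on $B(0,1+2\de)$, and $h(0)\le\kappa$. Harnack's inequality on the complex lines through $0$ gives $h\le3\kappa/\de=3\kappa^2$ on $B(0,1+\de)$. So on this ball
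\[
|JF|\ge e^{-3\kappa^2}\ge e^{-m}.
\]
Choose $x_0$ with $|x_0|\le1$ and $|F(x_0)|\ge e^m$, and let
\[
X:=\{x\in B(x_0,\de):\ |F(x)|\ge e^{m/2}\}\subset X_F .
\]
The function $\log|F|$ is subharmonic and at most $2m$. By the sub-mean inequality, $X$ occupies at least one third of $B(x_0,\de)$. Thus $\vol F(X)\ge c\de^{2n}e^{-6\kappa^2}$.

The set $F(X)$ meets only shells $\Sigma_j$ with $j\ge m/2$, and for these $\sigma_j\le2^{-(k/2)^\gamma}$. Since $\kappa^2=k^{2+2\tau}=o(k^\gamma)$, we obtain
\[
\mu(F(X))\ge2^{2n(k/2)^\gamma}\,c\,\de^{2n}e^{-6\kappa^2}\ge e^\kappa .\qedhere
\]
\end{proof}

Put $\e_k:=e^{-(6n+5)m}$, and let $\|\cdot\|_k$ be the supremum norm on $B(0,1+4\de)$.

\begin{lem}\label{lem7}
If $F,H\in\F_k$ and $\|F-H\|_k\le\e_k$, then the image of $H$ contains $F(X_F)$.
\end{lem}

\begin{proof}
By Cauchy's estimates, the first and second derivatives of $F$ have norm at most $e^{3m}$ on $B(0,1+4\de)$. Let $x\in X_F$. The least singular value of $F'(x)$ is at least
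\[
|JF(x)|\,\|F'(x)\|^{1-n}\ge e^{-3nm}.
\]
Put $s:=e^{-(3n+4)m}<\de$. For $|y-x|=s$, Taylor's formula gives
\[
|F(y)-F(x)|\ge e^{-3nm}s-e^{3m}s^2\ge\tfrac12e^{-(6n+4)m}>\e_k\ge|H(y)-F(y)| .
\]
By Rouch\'e's theorem for holomorphic maps, $H$ takes the value $F(x)$ in $B(x,s)$.
\end{proof}

\begin{lem}\label{lem8}
There is a set $\mathcal N_k\subset\F_k$ with at most $\exp(Cm^{2n+1})$ elements such that every $H\in\F_k$ satisfies $\|F-H\|_k\le\e_k$ for some $F\in\mathcal N_k$.
\end{lem}

\begin{proof}
Let $F\in\F_k$. On $B(0,1+4\de)$, the homogeneous part of $F$ of degree $l$ is bounded by $e^{2m}(1-\de/2)^l$. So the Taylor polynomial $\widetilde F$ of degree $m^2$ satisfies
\[
\|F-\widetilde F\|_k\le2\de^{-1}e^{2m-\de m^2/2}\le\e_k/4 .
\]
These polynomials lie in the ball of radius $2e^{2m}$ in a normed space of real dimension at most $Cm^{2n}$. If a subset of $\F_k$ is $\e_k$-separated, the corresponding polynomials are $\e_k/2$-separated. Comparing volumes, we see that the subset has at most
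\[
(1+8e^{2m}/\e_k)^{Cm^{2n}}\le\exp(Cm^{2n+1})
\]
elements. Let $\mathcal N_k$ be a maximal $\e_k$-separated subset.
\end{proof}

\subsection{Conclusion of the proof}
By Lemmas \ref{lem5}, \ref{lem6} and \ref{lem8}, the probability that $E$ misses $F(X_F)$ for some $F\in\mathcal N_k$ is at most
\[
\exp\big(C\,2^{(2n+1)k}-c\,e^{k^{1+\tau}}\big).
\]
This is summable in $k$. By the Borel--Cantelli lemma and Lemma \ref{lem7}, we can fix an infinite realisation $E$ which, for all large $k$, meets the image of every member of $\F_k$.

Let $F:\C^n\to\C^n$ be injective and holomorphic. The function $M(r):=\max_{|x|\le r}|F(x)|$ is continuous, increasing and unbounded. For large $k$ choose $r_k$ with $M(r_k)=\exp(2^k)$. Then $r_k\to\infty$, whereas $\prod_k(1+5k^{-1-\tau})<\infty$. Hence
\[
r_{k+1}\ge(1+5k^{-1-\tau})\,r_k\quad\text{for infinitely many }k.
\]
For all large $k$ of this kind we also have $r_k^n|JF(0)|\ge1$, so the map $x\mapsto F(r_kx)$ belongs to $\F_k$. Therefore $E$ meets $F(\C^n)$.

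It remains to see that $E$ is not tame. Take a Fatou--Bieberbach domain $\Omega=F(\C^n)\ne\C^n$. Its complement is unbounded. Indeed, otherwise $F^{-1}$ would extend to $\C^n$ by Hartogs' theorem, and $F$ would be onto. So $\C^n\setminus\Omega$ contains distinct points $q_j$ with $|q_j|\ge j$, and these form a tame set by Theorem \ref{thm1}. If $E$ were tame, some automorphism would map $\{q_j\}$ onto $E$. It would map $\Omega$ onto a Fatou--Bieberbach domain which misses $E$, and this is impossible. \qed

\section{Examples of tame sets}\label{sec8}

We close with four classes of sets to which Theorems \ref{thm1} and \ref{thm3} apply.\\

1) \emph{Finite unions.} Every discrete subset of $\C^n$ is a union of two tame sets \cite{RR}, so tameness is not preserved by unions. The hypothesis of Theorem \ref{thm1} is preserved. For instance, any finite union of translates of lattices is very tame, whether or not the lattices are commensurable.\\

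2) \emph{Deformed lattices.} Let $\Lambda\subset\C^n$ be an infinite discrete subgroup, and let $\psi:\Lambda\to\C^n$ satisfy $|\psi(v)-v|\le\theta|v|+C$ with $\theta<1$. Then $\psi(\Lambda)$ is an infinite set with $O(R^{2n})$ points in the ball of radius $R$, so it is very tame. Condition \eqref{wink} gives tameness only when $\Lambda$ has rank at most $2n-3$. Here the rank may be $2n$.\\

3) \emph{Random sets.} A Poisson process of constant intensity in $\C^n$ contains arbitrarily close pairs of points. By the law of large numbers it satisfies $N_E(R)=O(R^{2n})$ almost surely, and hence it is almost surely very tame.\\

4) \emph{Cocompact lattices.} By Theorem \ref{thm3}, every cocompact lattice in $\SL_m(\C)$, $m\ge2$, is tame. The same holds for any finite union of left and right translates of such lattices, since such a union is uniformly discrete.

\begin{thebibliography}{99}

\bibitem{B} G. T. Buzzard, Tame sets, dominating maps, and complex tori, Trans. Amer. Math. Soc. 355 (2003), 2557--2568.

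\bibitem{BL} G. T. Buzzard and S. S. Y. Lu, Algebraic surfaces holomorphically dominable by $\C^2$, Invent. Math. 139 (2000), 617--659.

\bibitem{CS} G. Costakis and M. Sambarino, Genericity of wild holomorphic functions and common hypercyclic vectors, Adv. Math. 182 (2004), 278--306.

\bibitem{DE} P. G. Dixon and J. Esterle, Michael's problem and the Poincar\'e--Fatou--Bieberbach phenomenon, Bull. Amer. Math. Soc. 15 (1986), 127--187.

\bibitem{F} F. Forstneri\v c, Stein Manifolds and Holomorphic Mappings, 2nd ed., Springer, 2017.

\bibitem{HW} D. Haussler and E. Welzl, $\varepsilon$-nets and simplex range queries, Discrete Comput. Geom. 2 (1987), 127--151.

\bibitem{OV} A. L. Onishchik and E. B. Vinberg, Lie Groups and Algebraic Groups, Springer, 1990.

\bibitem{RR} J.-P. Rosay and W. Rudin, Holomorphic maps from $\C^n$ to $\C^n$, Trans. Amer. Math. Soc. 310 (1988), 47--86.

\bibitem{S} C. L. Siegel, A mean value theorem in geometry of numbers, Ann. of Math. 46 (1945), 340--347.

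\bibitem{T} N. Tsirivas, Existence of common hypercyclic vectors for translation operators, arXiv preprint, 2014.

\bibitem{W1} J. Winkelmann, On tameness and growth conditions, Doc. Math. 13 (2008), 97--101.

\bibitem{W2} J. Winkelmann, Tame discrete subsets in Stein manifolds, J. Aust. Math. Soc. 107 (2019), 110--132.

\bibitem{W3} J. Winkelmann, Tame discrete sets in algebraic groups, Transform. Groups 26 (2021).

\end{thebibliography}

\end{document}
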